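\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Bowen's equation and periodic orbits]{Bowen's equation and periodic orbits for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
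We prove that for every rational map, the geometric pressure in Bowen's equation is the exponential growth rate of the corresponding sums over periodic orbits. Nothing is assumed about critical points or indifferent cycles, and the upper bound loses only a power of the period. This answers a question of Binder, Makarov and Smirnov and removes a hypothesis of Przytycki, Rivera-Letelier and Smirnov. The same method gives a quantitative form of Fatou's bound on non-repelling cycles: a rational or entire map with $m$ singular values has at most $C(m^4+m^2L^2\log 2L)$ fixed points with multiplier of modulus at most $L$, whatever its degree.
\end{abstract}

\maketitle

\section{Introduction}

For a hyperbolic rational map $f$ with Julia set $J$, the work of Bowen~\cite{Bow79} and Ruelle~\cite{Rue82} identifies $\dim_H J$ with the zero of the pressure $P(t)$ of the potential $-t\log|f'|$. In this setting the pressure can be read off from the multipliers of the cycles:
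\begin{equation}\label{eqn:per}
P(t)=\limsup_{n\to\infty}\frac1n\log\sum_{x\in J,\ f^n(x)=x}|(f^n)'(x)|^{-t}.
\end{equation}
This formula connects Bowen's equation with dynamical zeta functions. It underlies Ruelle's proof that the dimension varies analytically, as well as fast algorithms for computing it~\cite{JP02}.

Much of the theory survives without uniform expansion. For conformal maps with no critical points, Climenhaga~\cite{Cli11} showed that Bowen's equation computes the dimension of any set on which the lower Lyapunov exponents are positive and contraction is tempered. When critical points are present, one defines $P(t)$ by the variational principle, and the following holds~\cite{DU91,Prz93,PRS04}.

\begin{theorem}\label{thm:known}
Let $f$ be a rational map of degree at least two. For $t>0$, the number $P(t)$ is the supremum of the pressures of $-t\log|f'|$ on the hyperbolic subsets of $J$. The first zero $t_0$ of $P$ is the supremum of the dimensions of these subsets, and is also the least exponent of a conformal measure on $J$.
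\end{theorem}

The root $t_0$ equals $\dim_H J$ under weak expansion along the critical orbits~\cite{GS09,RLS14}, and for Feigenbaum maps whose Julia sets have zero area~\cite{AL08}, though not for every map~\cite{AL22}. The Legendre transform of $P$ gives the Lyapunov spectrum~\cite{GPR10}.

What is missing from this general theory is~\eqref{eqn:per}. Binder, Makarov and Smirnov~\cite{BMS03} obtained it for polynomials in the absence of indifferent cycles, and asked about the general case. Przytycki, Rivera-Letelier and Smirnov~\cite{PRS04} proved it for rational maps satisfying an extra hypothesis, which forbids exponentially large bunches of periodic orbits that stay close to one another. More recently, Przytycki~\cite{Prz25} settled the case of quadratic polynomials. As far as we know, the formula has remained open for general rational maps, and for general polynomials of degree three or more.

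The obstacle is that $f^n$ can be extremely close to the identity on a small disc, as happens near a Cremer point. Counting by degree allows about $d^n$ fixed points in such a disc, each contributing nearly $1$ to the sum in~\eqref{eqn:per}. The Fatou--Shishikura inequality~\cite{Shi87} gives no information, because these points may all be repelling.

We show that such a disc contains only $O(n^2)$ fixed points, and deduce~\eqref{eqn:per} for every rational map. The argument combines two classical ideas. The first is the Wiman--Valiron method, in the form due to Macintyre~\cite{Mac38} (see also~\cite{BRS08}). If $F(z)-z$ is small and has $N$ zeros in a disc, then near a suitable point of maximum modulus it resembles an exponential, and $F$ has about $\sqrt N$ regions that look like attracting petals. The second is Fatou's argument that a petal must capture a singular orbit~\cite{Mil06}. Our regions are not invariant, so one orbit could visit all of them in turn. However, we prove that each region is occupied by a singular orbit at \emph{one and the same time}, so there are no more regions than singular values.

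The degree of $F$ plays no part in this. We therefore also obtain a bound on the number of fixed points with bounded multiplier that depends only on the number of singular values, and that covers entire functions too. It complements the bounds on non-repelling cycles in~\cite{Shi87,EL92}, and the estimates of Langley and Zheng~\cite{LZ98} for the multipliers of large fixed points.

\section{Definitions and statement of results}

Let $f$ be a rational map of degree $d\geq2$, with Julia set $J$.

\begin{definition}
For an invariant Borel probability measure $\mu$ on $J$, let $h(\mu)$ be its entropy and $\chi(\mu)=\int\log|f'|\,d\mu$ its Lyapunov exponent, the derivative being taken in the spherical metric. One always has $\chi(\mu)\geq0$~\cite{Prz93}. The \emph{geometric pressure} and the \emph{root of Bowen's equation} are
\[
P(t)=\sup_\mu\big(h(\mu)-t\chi(\mu)\big),\qquad t_0=\inf\{t\geq0\mid P(t)\leq0\}.
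\]
\end{definition}

The function $P$ is convex and non-increasing, and $P(0)=\log d$. Thus $P(t)>0$ exactly when $t<t_0$, and $P(t_0)=0$.

\begin{definition}
Let $\Fix_n$ be the set of fixed points of $f^n$ in $J$, and put
\[
Z_n(t)=\sum_{x\in\Fix_n}|(f^n)'(x)|^{-t}.
\]
\end{definition}

\begin{theorem}\label{thm:main}
For every rational map $f$ of degree at least two there is a constant $C$ such that for all $n\geq1$ and $t\in\RR$,
\begin{equation}\label{eqn:upper}
Z_n(t)\leq C\big(n^4+81^{|t|}n^2\big)e^{nP(t)}.
\end{equation}
Furthermore,
\begin{equation}\label{eqn:equal}
\limsup_{n\to\infty}\frac1n\log Z_n(t)=P(t)\quad\text{for all }t\in\RR.
\end{equation}
In particular, $\sum_n n^{-6}Z_n(t)$ converges if and only if $t\geq t_0$.
\end{theorem}

Our second result concerns a single map $F$, which in applications is an iterate. The \emph{singular values} of a rational map are its critical values. Those of an entire function are its critical values and finite asymptotic values.

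\begin{theorem}\label{thm:count}
There is an absolute constant $C$ with the following property. Let $F$ be a rational map of degree at least two, or a transcendental entire function, with at most $m$ singular values. Then for every $L\geq1$, the number of fixed points $x$ with $|F'(x)|\leq L$, counted with multiplicity, is at most
\[
C\big(m^4+m^2L^2\log2L\big).
\]
\end{theorem}

We comment on the content and the sharpness of these statements.
\begin{enumerate}
\item By~\eqref{eqn:equal}, the series $\sum_n Z_n(t)u^n/n$ defining the dynamical zeta function has radius of convergence $e^{-P(t)}$. Whenever $\dim_HJ=t_0$, the last statement of Theorem~\ref{thm:main} expresses the Hausdorff dimension through multipliers alone. We do not address the separate question of when this equality holds.
\item Some power of $n$ is needed in~\eqref{eqn:upper}. For the period-doubling Feigenbaum polynomial, the cycles of period $n=2^k$ in the cascade have bounded multipliers, so $Z_n(t_0)\geq cn$ for these $n$, whereas $P(t_0)=0$.
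\item In Theorem~\ref{thm:count} the exponent of $L$ is optimal. A Latt\`es map of degree $D$ has at most four critical values, and all but boundedly many of its $D+1$ fixed points have multipliers of modulus $\sqrt D$. The maps $z+z^m$ show that the bound must grow at least linearly in $m$. We do not expect the fourth powers in either theorem to be optimal.
\end{enumerate}

The inequality $\geq$ in~\eqref{eqn:equal} is known. It comes from the following form of Katok's theorem, a consequence of~\cite[Theorem~11.6.1]{PU10}.

\begin{theorem}\label{thm:katok}
Let $\mu$ be an ergodic measure on $J$ with $\chi(\mu)>0$, and let $\eps>0$. For infinitely many $n$ there are at least $e^{n(h(\mu)-\eps)}$ points $x\in\Fix_n$ with $\big|\frac1n\log|(f^n)'(x)|-\chi(\mu)\big|<\eps$.
\end{theorem}

\section{An application to the multifractal formalism}

Consider the Legendre transform
\[
\LLL(\alpha)=\inf_{t\in\RR}\big(P(t)+t\alpha\big).
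\]
For non-exceptional maps, and $\alpha>0$ in the range of Lyapunov exponents, the set of points with exponent $\alpha$ has Hausdorff dimension $\LLL(\alpha)/\alpha$~\cite{GPR10}. The same function counts periodic orbits. Let $N_n(\alpha,\eps)$ be the number of $x\in\Fix_n$ for which $\frac1n\log|(f^n)'(x)|$ lies within $\eps$ of $\alpha$.

\begin{corollary}\label{cor:spectrum}
For every rational map of degree at least two and every $\alpha\geq0$,
\[
\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\log N_n(\alpha,\eps)\leq\LLL(\alpha).
\]
Equality holds if $\alpha>0$ is the exponent of an ergodic equilibrium state for some potential $-t\log|f'|$. Moreover, there is $C=C(f)$ such that for all $n\geq1$ and $L\geq1$,
\begin{equation}\label{eqn:Lt0}
\#\{x\in\Fix_n\mid |(f^n)'(x)|\leq L\}\leq Cn^4L^{t_0}.
\end{equation}
\end{corollary}

\begin{proof}
For each $t$ we have $N_n(\alpha,\eps)\leq Z_n(t)e^{n(t\alpha+|t|\eps)}$, so the inequality follows from~\eqref{eqn:upper}. An equilibrium state $\mu$ with exponent $\alpha$ satisfies $h(\mu)=P(t)+t\alpha\geq\LLL(\alpha)$, and Theorem~\ref{thm:katok} then gives equality. The left side of~\eqref{eqn:Lt0} is at most $L^{t_0}Z_n(t_0)$, and $P(t_0)=0$.
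\end{proof}

In particular, only subexponentially many cycles have subexponential multipliers. This is the part of the spectrum where approximation by hyperbolic sets gives no upper bound.

\section{An application to weakly repelling cycles}

If $f$ has $m$ singular values, then $f^n$ has at most $mn$. Theorem~\ref{thm:count} therefore gives a bound that is uniform over the whole parameter space.

\begin{corollary}
Let $f$ be a rational map of degree at least two, or a transcendental entire function, with at most $m$ singular values. For $L\geq1$, at most $C(mn)^4L^2\log2L$ fixed points of $f^n$ have multiplier of modulus at most $L$, where $C$ is an absolute constant.
\end{corollary}

For a rational map of degree $d$ one may take $m=2d-2$. For an entire function with finitely many singular values, it follows that the sum of $|(f^n)'(x)|^{-t}$ over the repelling fixed points of $f^n$ converges for every $t>2$.

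\begin{example}
Suppose that $f$ is rational, $f(0)=0$ and $|f'(0)|=1$. Since $|f(z)|\leq|z|+A|z|^2$ near $0$, there is $c>0$ such that $f^n$ maps $B(0,c/n)$ into $B(0,2c/n)$ for all $n$. By Corollary~\ref{cor:disc} below, $f^n$ has $O(n^2)$ fixed points in $B(0,c/(200n))$, whatever the rotation number.
\end{example}

The bound on bunches that was assumed in~\cite{PRS04} also holds for every map. We prove this at the end of Section~\ref{sec:main}.

\begin{corollary}\label{cor:bunch}
Let $f$ be a rational map of degree at least two, and let $\delta>0$. There is $r>0$ such that the following holds for all large $n$. If $E\subset\Fix_n$, and the spherical distance between $f^j(x)$ and $f^j(y)$ is less than $r$ for all $x,y\in E$ and all $j$, then $\#E\leq e^{\delta n}$.
\end{corollary}

\section{Preparatory results}\label{sec:prep}

In this section $F$ is a transcendental entire function or a rational map of degree at least two. In the entire case, $S$ is the set of singular values. In the rational case, $S$ is the set of critical values together with the point $F(\infty)$. We assume that $\#S\leq m$. Distances are Euclidean, and $C$ denotes absolute constants.

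The map $F^T$ is a covering over $\CC\setminus S_T$, where $S_T=\bigcup_{j<T}F^j(S)$, and the preimage of this set lies in $\CC$. Thus on a simply connected domain in $\CC\setminus S_T$, every branch of $F^{-T}$ is holomorphic and univalent.

We begin with a finite-time version of Fatou's argument. For small $\sigma>0$, set
\[
\Omega=\{\sigma/2<|w|<4,\ |\arg w|<3\pi/4\},\qquad
\Omega'=\{\sigma/4<|w|<8,\ |\arg w|<\pi\}.
\]

\begin{lemma}\label{lem:petals}
There is an absolute constant $\sigma\in(0,1/100)$ with the following property. Let $0<\eps\leq\sigma/100$, and consider a family of univalent maps $\psi\colon\Omega'\to\CC$ with pairwise disjoint images. Suppose that each $\psi$ in the family satisfies:
\begin{enumerate}[(a)]
\item for every $w\in\Omega$ we have $F(\psi(w))=\psi(w')$ for some $w'\in\Omega'$ with $|w'-w-\eps|\leq\sigma\eps/100$;
\item $|\psi(i\sigma)-\psi(2i\sigma)|\geq\frac14|\psi(i/8)-\psi(i/4)|$.
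\end{enumerate}
Then the family has at most $m$ members.
\end{lemma}

\begin{proof}
Let $T=\lceil1/\eps\rceil$, so that $1\leq T\eps\leq1+\eps$. It is enough to show that $\psi(\Omega)$ contains a point of $F^T(S)$ for each $\psi$ in the family.

Fix $\psi$, and iterate $w\mapsto w'$. By (a), for $j\leq T$ the $j$th iterate of $w$ is within $\sigma/50$ of $w+j\eps$, as long as the earlier iterates lie in $\Omega$. It follows that the first $T$ iterates do remain in $\Omega$ if $w\in B(1,2/3)$, or if $w=iy$ with $\sigma\leq y\leq1/4$. In the second case, denote the $T$th iterate by $w(y)$. It depends continuously on $y$, and
\begin{equation}\label{eqn:wy}
|w(y)-1-iy|\leq\sigma/10.
\end{equation}
In particular, $w(y)\in B(1,1/3)$.

Suppose that $\psi(B(1,2/3))$ is disjoint from $S_T$. Then there is a univalent map $g\colon B(1,2/3)\to\CC$ with $F^T\circ g=\psi$ and $g(w(\sigma))=\psi(i\sigma)$. Uniqueness of path lifting gives $g(w(y))=\psi(iy)$ for all $y\in[\sigma,1/4]$. By Koebe's distortion theorem and~\eqref{eqn:wy},
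\[
\frac{|\psi(i\sigma)-\psi(2i\sigma)|}{|\psi(i/8)-\psi(i/4)|}
\leq C\,\frac{|w(\sigma)-w(2\sigma)|}{|w(1/8)-w(1/4)|}\leq32C\sigma.
\]
This contradicts (b) if $\sigma<1/(128C)$.

Hence $F^j(s)\in\psi(B(1,2/3))$ for some $s\in S$ and some $j<T$. The next $T-j$ iterates of this point stay in $\psi(\Omega)$, so $F^T(s)\in\psi(\Omega)$.
\end{proof}

We fix this $\sigma$ from now on. The next lemma produces such a family whenever $F(z)-z$ grows too quickly.

\begin{lemma}\label{lem:slope}
Let $B\geq2$. Suppose that on the annulus $\{e^{-4}R<|z-b|<e^4R\}$ the map $F$ is holomorphic and satisfies $|F(z)-z|\leq B|z-b|$. For $|\re\tau|<4$ and $|s|<4$, put
\[
V(\tau)=\frac{F(z)-z}{z-b}\quad\text{with }z=b+Re^\tau,\qquad
\ph(s)=\log\max_{\re\tau=s}|V(\tau)|.
\]
Then $\ph$ is Lipschitz on $[-2,2]$ with constant $C(m^2+\log B)$.
\end{lemma}

\begin{proof}
Since $F$ is not the identity, $\ph$ is finite. It is convex by the three circles theorem, and $\ph\leq\log B$. Write $\ph'$ for its right derivative, and set
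\[
\eta=\sigma/1000,\qquad H=2\big(2\pi m+2\pi+\log(4/\sigma)\big).
\]
Suppose that $a_0=\ph'(s_0)\geq C_1(m^2+\log B)$ for some $s_0\in[-2,2]$. We shall reach a contradiction if the absolute constant $C_1$ is large enough. In particular, we may assume that $a_0\geq4H^2/\eta$ and $a_0\geq2\log B$.

\emph{Step 1: a point where $\ph$ is almost linear.} Define $s_{j+1}=s_j+2H/a_j$ and $a_{j+1}=\ph'(s_{j+1})$. As long as each step satisfies $a_{j+1}>(1+\eta/H)a_j$, the distance travelled is at most
\[
\frac{2H}{a_0}\sum_{j\geq0}(1+\eta/H)^{-j}\leq\frac{4H^2}{\eta a_0}\leq1.
\]
This cannot go on forever, because $\ph'(s_0+1)$ is finite. So there is $j$ with $s_{j+1}\leq s_0+1$ and $a_{j+1}\leq(1+\eta/H)a_j$. Let $s$ be the midpoint of $[s_j,s_{j+1}]$, and let $a=\ph'(s)\geq a_0$. On this interval the slopes of $\ph$ differ by at most $\eta a_j/H$, so
\begin{equation}\label{eqn:linear}
\ph(s+u)\leq\ph(s)+au+\eta\quad\text{for }|u|\leq H/a.
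\end{equation}
Also $s\leq3$, so convexity gives $\ph(s)\leq\log B-a\leq-a/2$.

\emph{Step 2: $V$ is almost an exponential.} Choose $\tau_0$ with $\re\tau_0=s$ and $|V(\tau_0)|=e^{\ph(s)}$, and put
\[
G(\xi)=V(\tau_0+\xi)e^{-a\xi}/V(\tau_0).
\]
Then $G(0)=1$, and $|G|\leq e^\eta$ for $|\xi|<H/a$ by~\eqref{eqn:linear}. The Schwarz--Pick lemma gives
\begin{equation}\label{eqn:G}
|G(\xi)-1|\leq3\eta\quad\text{for }|\xi|\leq H/(2a).
\end{equation}

\emph{Step 3: the petals.} Let $\eps=a|V(\tau_0)|$. Since $\eps\leq ae^{-a/2}$, we can make $\eps$ as small as we like by taking $C_1$ large. Choose $\theta\in[-\pi,\pi]$ with $V(\tau_0)e^{i\theta}=-\eps/a$. For $k=0,1,\dots,m$ and $w\in\Omega'$, define
\[
\xi_k(w)=\frac{i\theta+2\pi ik-\log w}{a},\qquad
\psi_k(w)=b+Re^{\tau_0+\xi_k(w)},
\]
using the principal logarithm. We have $|\xi_k|\leq H/(2a)<1/10$, and the sets $\xi_k(\Omega')$ are pairwise disjoint. So the maps $\psi_k$ are univalent and have pairwise disjoint images.

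For $w\in\Omega$, write $v=V(\tau_0+\xi_k(w))=-\eps G(\xi_k(w))/(aw)$. Since $F(z)-b=(z-b)(1+v)$ at $z=\psi_k(w)$, we have $F(\psi_k(w))=\psi_k(w')$, where
\[
\log w'=\log w-a\log(1+v)=\log w+\frac{\eps}{w}(1+E).
\]
Here $|E|\leq4\eta$, by~\eqref{eqn:G} and the smallness of $\eps$. It follows that $w'\in\Omega'$ and $|w'-w-\eps|\leq5\eta\eps$, which gives condition (a) of Lemma~\ref{lem:petals}. The ratio of the two distances in condition (b) is $(8\sigma)^{-1/a}$, so (b) holds too. We have found $m+1$ maps, contradicting that lemma.

This bounds the slopes of $\ph$ from above. To bound them from below, apply Steps 1 and 2 to $V(-\tau)$. In Step 3, take $\psi_k(w)=b+Re^{\tau_0-\xi_k(w)}$, where $\tau_0$ is the corresponding maximum point of $|V|$ and $V(\tau_0)e^{i\theta}=\eps/a$. The formula $\log w'=\log w+\eps(1+E)/w$ still holds, and the ratio in (b) becomes $(8\sigma)^{1/a}\geq1/4$.
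\end{proof}

\begin{proposition}\label{prop:winding}
Under the hypotheses of Lemma~\ref{lem:slope}, suppose that $F$ has no fixed point on the circle $|z-b|=R$. Then the winding number of $F(z)-z$ along this circle has absolute value at most $C(m^2+\log B)$.
\end{proposition}

\begin{proof}
Let $N\geq1$ be the Lipschitz constant given by Lemma~\ref{lem:slope}, and let $I(s)$ be the mean of $\log|V|$ over the circle $\re\tau=s$ in $\CC/2\pi i\ZZ$. By Jensen's formula, $I$ is convex and the winding number equals $I'(0)+1$.

Fix $s\in[-3/2,1/2]$. The function $\ph(s)+N-\log|V|$ is non-negative and superharmonic on the cylinder $|\re\tau-s|\leq1/2$, and it equals $N$ at some point of the central circle. The harmonic measure seen from that point has density bounded below by an absolute constant on the boundary circles. Therefore $\ph(s)+N-I(s+1/2)\leq CN$.

Since also $I\leq\ph$, we get $|I-\ph(0)|\leq CN$ on $[-1,1]$. Convexity now gives $|I'(0)|\leq CN$.
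\end{proof}

\begin{corollary}\label{cor:disc}
If $F$ is holomorphic on $B(b,R)$ and $|F(z)-z|\leq BR$ there, with $B\geq2$, then $F$ has at most $C(m^2+\log B)$ fixed points in $B(b,R/200)$, counted with multiplicity.
\end{corollary}

\begin{proof}
Choose $R'\in(R/200,e^{-4}R)$ so that no fixed point lies on $|z-b|=R'$. Apply Proposition~\ref{prop:winding} to this circle, with $200e^4B$ in place of $B$, and use the argument principle.
\end{proof}

We can now describe the fixed points in a disc that is far from $S$. Put $\kappa=10^{-7}$. If $D=B(b,R)$ is disjoint from $S$, we call $B(b,\kappa R)$ a \emph{cell}. Each fixed point $x$ in the cell is fixed by a unique branch $g_x$ of $F^{-1}$ on $D$. By Koebe's theorem, the values of $|g_x'|$ on $\overline{B}(b,R/2)$ differ by a factor of at most $81$.

\begin{lemma}\label{lem:cell}
Every cell satisfies one of the following.
\begin{enumerate}[(1)]
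\item It contains at most $Cm^2$ fixed points, counted with multiplicity.
\item Its fixed points are all repelling. The maps $g_x$ are contractions of $\overline{B}(b,R/2)$ into itself, and their images are pairwise disjoint. For each $L\geq1$, at most $64L^2$ of these points satisfy $|F'(x)|\leq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Koebe's one-quarter theorem, applied on $B(x,R/2)$, gives
\begin{equation}\label{eqn:quarter}
g_x(D)\supset B\big(x,R/(8|F'(x)|)\big).
\end{equation}
Suppose that some fixed point $x$ in the cell has $|F'(x)|\leq324$. Then $F$ maps $B(x,R/2592)$ into $D$. The disc with the same centre and $1/200$ of the radius contains the whole cell, so (1) follows from Corollary~\ref{cor:disc}.

Otherwise, $|g_x'|<1/4$ on $\overline{B}(b,R/2)$ for every $x$. Thus $g_x$ contracts this disc into itself, and $x$ is its only fixed point there. Distinct points $x$ therefore give distinct branches, and distinct branches have disjoint images. By~\eqref{eqn:quarter}, the discs $B(x,R/(8L))$ with $|F'(x)|\leq L$ are disjoint subsets of $D$, so there are at most $64L^2$ of them.
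\end{proof}

In case (2) we say that the cell is \emph{contracting}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section the constants $C$ may depend on $f$. We use the two coordinates $z$ and $1/z$, so that every point lies in the closed unit disc of one of them. Fix two disjoint repelling cycles of length at least three. Choose $\delta_0\in(0,1)$ so that in either coordinate, no disc of radius $\delta_0$ centred in the closed unit disc meets both cycles.

\begin{lemma}\label{lem:cover}
For every $n$, all but at most $Cn^4$ fixed points of $f^n$ are covered by at most $Cn^2$ contracting cells $B(b,\kappa R)$ for $F=f^n$, with $b\in J$, $|b|\leq1$ and $R\leq\delta_0$ in one of the two coordinates.
\end{lemma}

\begin{proof}
By symmetry, we need only consider fixed points with $|x|\leq1$. We may take $m=(2d-2)n+1$ in Section~\ref{sec:prep}.

Let $\Lambda\geq2$ be a Lipschitz constant for $f$ in the spherical metric. For a small absolute constant $c>0$, the map $F$ sends $B(x,c\Lambda^{-n})$ into $B(0,2)$ for each such fixed point $x$. By Corollary~\ref{cor:disc}, with $B$ a constant multiple of $\Lambda^n$, there are at most $Cn^2$ fixed points in $B(x,2\eps_n)$, where $\eps_n=c\Lambda^{-n}/400$. Hence at most $Cn^3$ of our fixed points lie within $\eps_n$ of $S$.

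For each remaining fixed point $x$, let $R(x)=\min(\delta_0,\dist(x,S))$. Sort those with $R(x)<\delta_0$ according to a nearest point of $S$ and the dyadic interval containing $R(x)$, and put the rest into one further class. This gives at most $Cm\log(1/\eps_n)\leq Cn^2$ classes. By taking a maximal separated subset, we can cover each class with boundedly many cells $B(b,\kappa R(b))$ centred at its own points.

By Lemma~\ref{lem:cell}, the cells that are not contracting contain at most $Cn^2\cdot m^2\leq Cn^4$ fixed points altogether. The centre of a contracting cell is a repelling fixed point, so it lies in $J$.
\end{proof}

\begin{lemma}\label{lem:ifs}
Let $X$ be the set of fixed points of $F=f^n$ in a contracting cell. Then for every $t\in\RR$,
\[
\sum_{x\in X}|F'(x)|^{-t}\leq81^{|t|}e^{nP(t)}.
\]
\end{lemma}

\begin{proof}
Denote the sum by $Z$, and assume that $X\neq\emptyset$. The contractions $g_x$ have disjoint images, so $F$ acts on their limit set as the full shift on the alphabet $X$. Repelling periodic points are dense in this limit set, so it is contained in $J$.

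Let $\nu$ be the Bernoulli measure with weights $p_x=|F'(x)|^{-t}/Z$. On the image of $\overline{B}(b,R/2)$ under $g_x$, the function $|F'|$ is within a factor $81$ of $|F'(x)|$. Thus
\begin{align*}
h_\nu(F)-t\int\log|F'|\,d\nu
&\geq\sum_xp_x\big(-\log p_x-t\log|F'(x)|\big)-|t|\log81\\
&=\log Z-|t|\log81.
\end{align*}
Passing from the Euclidean to the spherical derivative changes $\log|F'|$ by a bounded coboundary on the limit set, and so does not affect the integral. Consequently the left side equals $n(h(\mu)-t\chi(\mu))$, where $\mu=\frac1n\sum_{j<n}f^j_*\nu$. This is at most $nP(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The orbit of any $x\in\Fix_n$ carries an invariant measure with exponent $\frac1n\log|(f^n)'(x)|$. Hence $|(f^n)'(x)|^{-t}\leq e^{nP(t)}$. Use this bound for the $Cn^4$ exceptional points of Lemma~\ref{lem:cover}, and use Lemma~\ref{lem:ifs} for each of the $Cn^2$ cells. This proves~\eqref{eqn:upper}, and with it the inequality $\leq$ in~\eqref{eqn:equal}.

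For the reverse inequality, Theorem~\ref{thm:katok} gives
\[
\limsup_{n\to\infty}\frac1n\log Z_n(t)\geq h(\mu)-t\chi(\mu)
\]
for every ergodic $\mu$ with $\chi(\mu)>0$. The supremum of the right side over these measures is $P(t)$. For $t>0$ this follows from Theorem~\ref{thm:known}. For $t\leq0$ it holds because $P(t)\geq\log d$, while a measure with $\chi(\mu)=0$ has $h(\mu)=0$ by Ruelle's inequality.

Finally, if $t\geq t_0$ then $Z_n(t)=O(n^4)$ by~\eqref{eqn:upper}. If $t<t_0$, then $Z_n(t)$ grows exponentially along a subsequence by~\eqref{eqn:equal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bunch}]
We first recall a standard shrinking property. For each $r>0$ there is $k_0$ such that for every disc $D=B(b,R)$ with $b\in J$, $|b|\leq1$ and $R\leq\delta_0$, and every univalent branch $g$ of $f^{-k}$ on $D$ with $k\geq k_0$, the set $g(B(b,R/2))$ has spherical diameter less than $r$. Indeed, each such branch omits one of our two cycles, so the rescaled branches form a normal family. If the claim failed, some sequence of them with $k\to\infty$ would have a non-constant limit. Their images would then contain a fixed open set $U$ meeting $J$. This is impossible, since $f^k(U)\supset J$ for all large $k$.

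By Lemma~\ref{lem:cover}, it suffices to bound the number of points of $E$ in one contracting cell. Fix $x_0\in E$. As $x$ ranges over the points of $E$ in the cell, the points $g_x(b)$ are distinct preimages of $b$ under $f^n$. By the shrinking property, $f^j(g_x(b))$ is within $2r$ of $f^j(x_0)$ for $j\leq n-k_0$.

Construct these preimages from $b$ one step at a time. There are at most $d$ choices at each step. For $j\leq n-k_0$ and small $r$, there is at most one choice unless $f^j(x_0)$ is within $Cr$ of a critical point in $J$. Such critical points are not periodic. So given $q$, we can take $r$ small enough that successive visits to the $Cr$-neighbourhood of any one of them are at least $q$ steps apart. We conclude that
\[
\#E\leq Cn^4+Cn^2d^{\,k_0+(2d-2)(n/q+1)},
\]
and it remains to choose $q$ large.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}

Here the constants are absolute again. We can no longer use a Lipschitz bound to dispose of the fixed points close to $S$. Instead we study them in logarithmic coordinates, as in~\cite{EL92}.

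Consider an annulus $A=\{r_1<|z|<r_2\}$, with $0\leq r_1<r_2\leq\infty$ and $A\neq\CC\setminus\{0\}$. Let $\Sigma=\exp^{-1}(A)$, a vertical strip of width $W=\log(r_2/r_1)\in(0,\infty]$. The \emph{depth} $\rho(w)$ of a point $w\in\Sigma$, or of $e^w\in A$, is the distance from $w$ to $\partial\Sigma$.

\begin{lemma}\label{lem:annulus}
Let $F$, $S$ and $m$ be as in Section~\ref{sec:prep}, and suppose that $A$ is disjoint from $S\cup\{F(0)\}$. For $L\geq1$, the number of fixed points in $A$ with depth at least $128$ and $|F'(x)|\leq L$, counted with multiplicity, is at most $C(m^2+L^2\log2L)$.
\end{lemma}

\begin{proof}
Let $U$ be a component of $F^{-1}(A)$. Then $U\subset\CC\setminus\{0\}$, and $F\colon U\to A$ is a covering of some degree $\ell\in\{1,2,\dots,\infty\}$. There is a holomorphic map $H\colon\Sigma\to\CC$ such that $e^H$ is a universal covering of $U$ and $F(e^{H(w)})=e^w$. Its deck group is $2\pi i\ell\ZZ$, understood to be trivial if $\ell=\infty$. The fixed points in $U$ correspond to the solutions of
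\begin{equation}\label{eqn:fix}
H(w)-w\in2\pi i\ZZ
\end{equation}
modulo the deck group, and the multiplier of such a point is $1/H'(w)$.

The map $e^H$ omits $0$ and is univalent on the disc of radius $\min(\rho(w),\pi\ell)$ about $w$. By the one-quarter theorem,
\begin{equation}\label{eqn:H1}
|H'(w)|\leq\frac{4}{\min(\rho(w),\pi\ell)}.
\end{equation}
If $\ell<\infty$, then $H(w+2\pi i\ell)=H(w)+2\pi i\omega$, where $\omega$ is the winding number about $0$ of a simple closed curve. Thus $\omega\in\{-1,0,1\}$. If $\ell=\infty$, we put $\omega=0$.

For finite $\ell$, the function $H'$ is periodic with mean $\omega/\ell$, and is bounded by $4/\ell$ on $\{\rho\geq\ell\}$. If $\rho(w)\geq2\ell$, its $k$th Fourier coefficient on the vertical line through $w$ is therefore at most $(4/\ell)e^{-|k|(\rho(w)/\ell-1)}$. Summing over $k\neq0$ gives
\begin{equation}\label{eqn:H2}
\Big|H'(w)-\frac\omega\ell\Big|\leq\frac{35}{\ell}e^{-\rho(w)/\ell}\quad\text{when }\rho(w)\geq2\ell.
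\end{equation}
We divide the fixed points to be counted into two kinds.

\emph{First kind: $\omega=0$, or the depth is less than $40\ell$.} Consider such points with depth in $[\eta,2\eta)$, where $\eta\geq128$ is a power of two. If $U$ contains one of them, then $\omega=0$ or $\ell>\eta/40$. In either case, \eqref{eqn:H1} and~\eqref{eqn:H2} give
\begin{equation}\label{eqn:slow}
|H'|\leq70/\eta<1\quad\text{on the convex set }\{\rho\geq\eta/2\}.
\end{equation}
In particular, these fixed points are simple, and $\eta\leq70L$.

Let $Y\subset\Sigma$ be the set of all solutions of~\eqref{eqn:fix} that represent them. By~\eqref{eqn:slow}, the map $H(w)-w$ is injective on $Y$, and its values at two points of $Y$ at distance less than $\eta$ differ by at most $\eta+70$. These values lie in $2\pi i\ZZ$. So the discs $B(w,\eta/2)$ with $w\in Y$ overlap at most $C\eta$ times. For each $w\in Y$, the mean value inequality gives
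\[
L^{-2}\leq|H'(w)|^2\leq\frac{4}{\pi\eta^2}\int_{B(w,\eta/2)}|H'|^2.
\]
Sum this over $Y$ modulo the deck group. We find that the number of our fixed points in $U$ is at most $CL^2/\eta$ times the area, in the metric $|dz|/|z|$, of the image under $e^H$ of the union of these discs.

By~\eqref{eqn:slow}, this image lies within distance $35$, in the same metric, of the set of points of depth in $[\eta,2\eta)$. That neighbourhood has area at most $C\eta$, and different components $U$ are disjoint. Hence each $\eta$ contributes at most $CL^2$ fixed points in all. There are at most $C\log2L$ values of $\eta$.

\emph{Second kind: $\omega\neq0$ and the depth is at least $40\ell$.} Suppose that $U$ contains such a point $x$, and let $\Sigma'=\{\rho\geq10\ell\}$. Then $W\geq80\ell$, so $\Sigma'$ has width at least $3W/4$. By~\eqref{eqn:H2}, we have $|H'-\omega/\ell|\leq1/(500\ell)$ on $\Sigma'$, and hence $\ell\leq2L$.

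Integrating~\eqref{eqn:H2} shows that the periodic function $H(w)-\omega w/\ell$ varies by less than $1/10$ on $\Sigma'$. By Rouch\'e's theorem, $H(\Sigma')$ therefore contains the image of $\Sigma'$ under an affine map with derivative $\omega/\ell$, apart from a margin of width $1/5$ on each side. It follows that $U$ contains a round annulus centred at $0$ which contains $x$ and has logarithmic width at least $W/(2\ell)$.

Suppose first that $\omega=\ell=1$ for one of these components. Since~\eqref{eqn:fix} has a solution in $\Sigma'$, we have $|\re(H(w)-w)|<1/10$ on $\Sigma'$. Thus $U$ contains all points of depth at least $11$, and $|F(z)|\leq2|z|$ at those points. By Proposition~\ref{prop:winding} and the argument principle, there are at most $Cm^2$ fixed points between any two circles of depth at least $20$ that are free of fixed points. This proves the lemma in this case.

Otherwise $\omega/\ell\leq1/2$ for each of these components, and so $H(w)-w$ is univalent on $\Sigma'$. It changes by $2\pi i(\omega-\ell)$ under the generator of the deck group. Therefore $U$ contains at most $\ell-\omega\leq2\ell$ fixed points of the second kind, all simple.

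The round annuli found above are concentric and disjoint, and each meets $A$. If $W=\infty$, each has infinite width, so there are at most two of them. If $W<\infty$, all but at most two are contained in $A$, and comparing widths gives $\sum1/\ell\leq2$ for those. Since $\ell\leq2L$, the number of fixed points of the second kind is at most
\[
\sum2\ell\leq2(2L)^2\cdot2+2\cdot4L\leq CL^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
If $F$ is rational, choose a coordinate in which $\infty$ is not fixed. The set $S$ of Section~\ref{sec:prep} has at most $m+1$ points, and at least one of them is finite.

A multiple fixed point has multiplier $1$, so Corollary~\ref{cor:disc} applies with $B=2$ on a small disc around it. Its multiplicity is thus at most $Cm^2$, and the fixed points lying in $S$ contribute at most $Cm^3$.

For each $s\in S\cap\CC$, draw the circle of radius $1$ centred at $s$, and the circles centred at $s$ through the other finite points of $S\cup\{F(s)\}$. They divide $\CC\setminus\{s\}$ into at most $m+3$ annuli, and after a translation Lemma~\ref{lem:annulus} applies to each. Altogether we have at most $Cm^2$ circles and at most $Cm^2$ annuli.

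Let $x\notin S$ be a fixed point with $|F'(x)|\leq L$, and let $s$ be a nearest point of $S$. Suppose first that $x$ has depth at least $128$ in one of the annuli centred at $s$. By Lemma~\ref{lem:annulus}, such points contribute at most $Cm^2(m^2+L^2\log2L)$.

Otherwise, $\dist(x,S)=|x-s|$ is within a factor $e^{128}$ of the radius of one of the circles centred at $s$. For each circle, these points can be covered by boundedly many cells $B(b,\kappa\dist(b,S))$. By Lemma~\ref{lem:cell}, each cell contributes at most $C(m^2+L^2)$, so these points contribute at most $Cm^2(m^2+L^2)$. Adding the three contributions proves the theorem.
\end{proof}

\end{document}
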